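\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand\R{{\mathbb R}}
\newcommand\Z{{\mathbb Z}}
\newcommand\T{{\mathbb T}}
\newcommand\E{{\mathbb E}}
\newcommand\DD{{\mathbb D}}
\newcommand\PP{{\mathbf P}}
\newcommand\GG{{\mathcal G}}
\newcommand\MM{{\mathcal M}}
\newcommand\eps{\varepsilon}
\newcommand\lc{\lessapprox}
\DeclareMathOperator*{\avg}{avg}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{defin}[theo]{Definition}
\newtheorem{rems}[theo]{Remarks}
\numberwithin{equation}{section}

\begin{document}

\title[Chaos propagation beyond logarithmic times]
{Chaos propagation beyond logarithmic times for tagged particles in a hard sphere gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the deterministic dynamics of hard spheres of diameter $\eps$ at equilibrium, in the Boltzmann--Grad scaling. We prove that tagged particles move like independent linear Boltzmann processes during $\exp(c|\log\eps|/\log|\log\eps|)$ mean free times. To our knowledge, earlier derivations for this system were limited to a power of $\log|\log\eps|$ mean free times. The new range exceeds every power of $|\log\eps|$, so it extends far beyond the time at which the collision history of one particle is expected to contain the whole gas. As a consequence, we derive Brownian motion with a Knudsen number as small as $N^{-c/\log\log N}$. The proof does not expand over collision histories. We construct perturbations of the initial configuration which almost preserve the Gibbs measure, keep the entire past of the gas in place, and rotate the present velocity of one particle (\emph{stability estimate}). The average over these perturbations involves only a bounded number of flights, and we compute it (\emph{consistency estimate}).
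\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{The Boltzmann equation}

Let $M(v)=(2\pi)^{-3/2}e^{-|v|^2/2}$. A particle moving through a dilute gas of hard spheres at equilibrium is expected to obey the \emph{linear Boltzmann equation}
\begin{equation}\label{eq:LB}
\partial_tf+v\cdot\nabla_xf=\int_{\R^3\times\mathbb S^2}((v-v_*)\cdot\omega)_+\big(f(v')M(v_*')-f(v)M(v_*)\big)\,dv_*\,d\omega,
\end{equation}
where
\begin{equation}\label{eq:rule}
v'=v-((v-v_*)\cdot\omega)\,\omega,\qquad v_*'=v_*+((v-v_*)\cdot\omega)\,\omega .
\end{equation}
This is the forward equation of a Markov process, which we call the \emph{Boltzmann process}. A particle with velocity $w$ flies straight and meets partners $(v_*,\omega)$ at the rate
\[
\lambda_w(dv_*\,d\omega)=((w-v_*)\cdot\omega)_+M(v_*)\,dv_*\,d\omega .
\]
At each encounter its velocity jumps according to \eqref{eq:rule}. The total rate $\nu(w)=\pi\int|w-v_*|M(v_*)\,dv_*$ is bounded below by a constant $\nu_0>0$. The rate of jumps from $w$ to $w'$ has the density
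\begin{equation}\label{eq:b}
b(w,w')=\frac{1}{\sqrt{2\pi}\,|w'-w|}\exp\Big(-\frac{(w'\cdot(w'-w))^2}{2|w'-w|^2}\Big).
\end{equation}

\subsection{Deriving the Boltzmann equation from hard spheres}

Consider $N$ spheres of diameter $\eps$ in the torus $\T=(\R/\Lambda\Z)^3$, with
\begin{equation}\label{eq:scaling}
N\eps^2=\Lambda^3,\qquad 1\le\Lambda\le\eps^{-1}.
\end{equation}
The mean free path and the mean free time are then of order one. The spheres fly freely and collide according to \eqref{eq:rule}, where $\omega$ is the direction of the line of centres. The \emph{Gibbs measure} $\mu_N$ gives them independent velocities with law $M$, and positions which are uniform subject to the exclusion condition. The flow is defined almost everywhere and preserves $\mu_N$ \cite{Al}. We write $z_i(t)=(x_i(t),v_i(t))$.

Kac \cite{Kac} replaced this dynamics by a random collision process, and asked how the long-time behaviour of the particles is related to that of the kinetic equation. For his process, Mischler and Mouhot \cite{MM10,MM13} proved that chaos propagates uniformly in time. In \cite{MM13} they also point out the problem behind Kac's model: to show that the positions, regarded as hidden variables, make the velocities Markovian. For Newtonian hard spheres, the only randomness lies in the initial configuration. The question is for how long it can imitate fresh randomness at each collision.

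\subsection{Goals, existing results and method}

Lanford \cite{La} derived the nonlinear Boltzmann equation for a fraction of the mean free time. Van Beijeren, Lanford, Lebowitz and Spohn \cite{BLLS} derived \eqref{eq:LB} for a tagged particle on any fixed time interval. Bodineau, Gallagher and Saint-Raymond \cite{BGS} let the number of mean free times grow like a power of $\log\log N$, and so obtained Brownian motion from hard spheres. Their result is the closest to ours; its error estimate was improved in \cite{Fo}. Equilibrium fluctuations are treated on comparable time scales in \cite{BGSS2}. Deng, Hani and Ma \cite{DHM} derived the nonlinear equation as long as it has a smooth solution, again up to a power of $\log|\log\eps|$ mean free times; see \cite{DJW} for short-range potentials. Polynomial times are known for the random Lorentz gas \cite{LT}, where the obstacles do not move.

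These works on interacting particles expand over collision histories. The history of a particle after a time $t$ is expected to contain $e^{ct}$ particles. For $t\gg\log N$ it contains the whole gas and is no longer a tree. Our goal is to pass this barrier. The method has three parts.

\smallskip
\emph{(1) Hidden randomness.} We regard an orbit as the solution of a boundary value problem, with positions prescribed at both ends. Spheres are convex, so this problem is stable with polynomial constants, however many collisions occur. We can therefore move the end point of one particle by a high power of $\eps$ while all other collisions stay in place, and this hardly changes the Gibbs measure. After $k$ further collisions, with $k$ an absolute constant, the perturbation has grown to an angle $\eps^{1/8}$. Thus the direction of a flight is still random when the past is known.

\emph{(2) Spreading of a perturbation.} Removing one particle changes at most $\eps^{-\theta}$ trajectories during a time of order $|\log\eps|/\log|\log\eps|$. It follows that, for $k$ consecutive flights, a tagged particle can be replaced by a test particle which does not act on the gas.

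\emph{(3) A quenched Poisson law.} In a typical configuration, a narrow bundle of straight rays meets the gas according to the rate $\lambda_w$.

\smallskip
Several ingredients are borrowed. The monotone quadratic form in (1) is classical for semi-dispersing billiards \cite{SC}. Conditioning on unstable manifolds is the idea behind the standard pairs of Chernov and Dolgopyat \cite{CD}. The proof of Lemma~\ref{lem:linked} adapts the tree estimate for collision clusters of \cite{PS,BGSS1} to two simultaneous dynamics. Part (3) is an analogue, for moving and interacting obstacles, of the quenched theorem of \cite{BBS} for the Lorentz gas. The division into an abstract theorem, a stability estimate and a consistency estimate follows \cite{MM10}.

\subsection{Main results}

A Boltzmann process is called stationary if its initial law is $\Lambda^{-3}M(v)\,dx\,dv$.

\begin{theo}\label{theo:main}
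There are absolute constants $c,C,\eps_0>0$ with the following property. Assume \eqref{eq:scaling} with $\eps\le\eps_0$, and let
\begin{equation}\label{eq:T}
T=\Big\lfloor\exp\Big(c\,\frac{|\log\eps|}{\log|\log\eps|}\Big)\Big\rfloor,\qquad 1\le K\le T .
\end{equation}
The hard sphere system with initial law $\mu_N$ can be coupled with $K$ independent stationary Boltzmann processes $(\bar x_i,\bar v_i)$ in such a way that:
\begin{itemize}
\item[(i)] with probability at least $1-C/T$,
\[
\max_{i\le K}\Big(\sup_{0\le t\le T}|x_i(t)-\bar x_i(t)|+\int_0^T|v_i(t)-\bar v_i(t)|\,dt\Big)\le\frac CT;
\]
\item[(ii)] for each $t\in[0,T]$, with probability at least $1-C/T$, we have $\max_{i\le K}|v_i(t)-\bar v_i(t)|\le C/T$.
\end{itemize}
\end{theo}

The first consequence is chaos propagation, uniformly on $[0,T]$, for tagged particles which start out of equilibrium.

\begin{cor}\label{cor:chaos}
Let $f_t$ solve \eqref{eq:LB}, where $f_0=\Lambda^{-3}\varphi M$ is a probability density and $\varphi\in W^{1,\infty}$. For $\psi\in W^{1,\infty}((\T\times\R^3)^K)$,
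\[
\sup_{0\le t\le T}\Big|\int\psi(z_1(t),\dots,z_K(t))\prod_{i\le K}\varphi(z_i(0))\,d\mu_N-\int\psi\,f_t^{\otimes K}\Big|
\le\frac{CK}{T}\,\|\varphi\|^K_{W^{1,\infty}}\|\psi\|_{W^{1,\infty}} .
\]
\end{cor}

The second consequence is the diffusive limit. Let $\mathcal L$ be the generator of the velocity in the Boltzmann process, and let $D_0=\frac13\int v\cdot(-\mathcal L)^{-1}v\,M\,dv$.

\begin{cor}\label{cor:BM}
Let $\eps\to0$ and $\alpha\to\infty$ with $\alpha^2/T\to0$, and let $K$ be fixed. Under $\mu_N$, the processes $t\mapsto\alpha^{-1}\int_0^{\alpha^2t}v_i(s)\,ds$, $i\le K$, converge in law, locally uniformly, to independent Brownian motions with covariance $2D_0\,t\,\mathrm{Id}$.
\end{cor}

\begin{rems}\rm
(1) Taking $\Lambda=\alpha$ and rescaling to the unit torus gives the setting of \cite{BGS}, with Knudsen number $1/\alpha$. There the condition is $\alpha\ll\sqrt{\log\log N}$. Corollary~\ref{cor:BM} allows $\alpha\le N^{c'/\log\log N}$.

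(2) The dynamics is not modified in any way. All $N$ spheres interact, and there is no noise and no truncation.
\end{rems}

\subsection{Some open questions and extensions}

The theorem falls short of the full problem in two respects.
\begin{itemize}
\item The time $T$ is not a power of $1/\eps$. The factor $\log|\log\eps|$ in \eqref{eq:T} comes from Lemma~\ref{lem:damage}, where we use the largest cluster in each time window instead of a typical one.
\item The gas as a whole is at equilibrium, and we use the invariance of $\mu_N$ throughout. We prove nothing about the nonlinear equation on these time scales.
\end{itemize}

\subsection{Plan of the paper}

Section~\ref{sec:setting} describes how we discretize and read the trajectories. Section~\ref{sec:abstract} proves an abstract coupling theorem under four assumptions. Section~\ref{sec:tools} studies a bounded number of consecutive flights in the hard sphere gas. Section~\ref{sec:HS} verifies the four assumptions, and Section~\ref{sec:compl} proves the corollaries.

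\section{The abstract setting}\label{sec:setting}

\subsection{Flights and cells}

Fix an integer $k\ge1$, a large integer $T$, and integers $K\le T$ and $V\in[\log T,(\log T)^2]$. Let $a$ be the power of $1/2$ in $(T^{-10}/2,T^{-10}]$, and set
\[
L_0=\lceil 20\,\nu_0^{-1}\log T\rceil,\qquad L=(k+5)L_0 .
\]
We consider $K$ random paths $(x_i(t),v_i(t))_{t\ge-L}$ on a probability space $(\Omega,\mu)$. Each $v_i$ is piecewise constant and is the time derivative of $x_i$.

A \emph{flight} is a maximal interval of constant velocity. In this section and the next, we only consider positive times, and the \emph{first flight} starts at time $0$. The \emph{outcome} of a flight consists of its duration and the velocity which follows it.

We divide $[0,L_0)\times[-V,V)^3$ into cubes of side $a$, called \emph{cells}. All other outcomes form one additional cell, denoted by $*$. We divide the initial states in the same way, using spatial cubes of side between $a/2$ and $a$.

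Let $\Pi(w,\cdot)$ be the law of the cell of the outcome for a Boltzmann process started with velocity $w$. The outcome has density $e^{-\nu(w)\tau}b(w,w')$. By \eqref{eq:b}, $\int|\nabla_wb(w,w')|\,dw'\le C(1+|w|)$. Hence
\begin{equation}\label{eq:Pi}
\|\Pi(w,\cdot)-\Pi(\tilde w,\cdot)\|_{\ell^1}\le CV|w-\tilde w|\qquad\text{for }|w|,|\tilde w|\le2V .
\end{equation}

\subsection{Histories}\label{sec:hist}

We read the paths in the following order. First we read the cells of the $K$ initial states, and then the cells of the first flights of particles $1,\dots,K$. The \emph{clock} of a particle is the sum of the durations of its flights read so far, each rounded down to $a\Z$. At each further step we read the next flight of the particle with the smallest clock, breaking ties by the label. We stop when $*$ is read, when all clocks exceed $T$, or when $T^4$ flights have been read. The list of the cells read so far is the \emph{history}.

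Clocks differ from true times by at most $T^4a\le1$. This has two consequences. Every flight which is read starts before time $T+1$. Moreover, if a flight starts at time $t$, then every flight read before it starts before time $t+1$.

For $n\ge1$, \emph{flight $(i,n)$} is the flight of particle $i$ which starts at its $(n+k)$-th jump after time $-L$, provided that this jump occurs at a positive time. We denote by $H_{i,n}$ the history just before this flight is read, by $w_{i,n}$ its velocity, and by $\xi_{i,n}$ the cell of its outcome. If the flight does not exist or is never read, we put $H_{i,n}=\dagger$. The index $(i,0)$ refers to the first flight of particle $i$.

A \emph{test function} is a function $A(H,\zeta)\in[-1,1]$ of a history and a cell, with $A(\dagger,\cdot)=0$. We write
\[
[A](H,\xi,w)=A(H,\xi)-\sum_\zeta A(H,\zeta)\,\Pi(w,\zeta).
\]

\section{The abstract theorem}\label{sec:abstract}

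\subsection{Assumptions for the abstract theorem}

Let $\DD$ be the unit disc of $\R^2$. The symbol $\avg$ denotes an average with respect to area. Let $\eta>0$.

\medskip\noindent
\textbf{(A1) A priori bounds.} The mean number of jumps of each path in $[-L,2T]$ is at most $C_0T$. With probability at least $1-\eta$, every path jumps at least $k$ times in $[-L,0]$. The law of the initial cells is within $\eta$, in total variation, of their law for independent stationary Boltzmann processes.

\medskip\noindent
\textbf{(A2) First flights.} For each $i$ and each test function $A$,
\[
\big|\E\,[A](H_{i,0},\xi_{i,0},w_{i,0})\big|\le\eta .
\]

\noindent
\textbf{(A3) Stability of the history.} There is an event $\GG$ with $\mu(\GG^c)\le\eta$ such that, for each $i\le K$ and $n\ge1$, there are injective maps $\Theta_e:\GG\to\Omega$, depending measurably on $e\in\DD$, with
\begin{gather*}
(1-\eta)\mu(E)\le\mu(\Theta_eE)\le(1+\eta)\mu(E)\qquad\text{for }E\subset\GG,\\
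H_{i,n}(\Theta_eZ)=H_{i,n}(Z)\qquad\text{whenever }Z,\Theta_eZ\in\GG .
\end{gather*}

\noindent
\textbf{(A4) Consistency.} For these maps, each $Z\in\GG$ and each test function $A$,
\[
\Big|\avg_{e\in\DD}\mathbf 1_\GG(\Theta_eZ)\,[A]\big(H_{i,n}(Z),\xi_{i,n}(\Theta_eZ),w_{i,n}(\Theta_eZ)\big)\Big|
\le\eta+2\avg_{e\in\DD}\mathbf 1_{\GG^c}(\Theta_eZ).
\]

\subsection{Statement of the result}

\begin{theo}\label{theo:abstract}
Assume {\rm(A1)--(A4)} with $\eta\le T^{-9}$. Then the paths can be coupled with independent stationary Boltzmann processes so that {\rm(i)} and {\rm(ii)} of Theorem~\ref{theo:main} hold, with $C$ depending only on $C_0$.
\end{theo}

\subsection{Proof of Theorem~\ref{theo:abstract}}

\emph{Step 1: One flight.} Let $F=[A](H_{i,n},\xi_{i,n},w_{i,n})$ with $n\ge1$, so that $|F|\le2$. By (A3), the image of $\mu|_\GG$ under $\Theta_e$ is within $C\eta$ of $\mu$ in total variation, and $\mu(\GG\cap\Theta_e^{-1}\GG^c)\le2\eta$. Therefore
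\[
\E F=\int_\GG\mathbf 1_\GG(\Theta_eZ)\,F(\Theta_eZ)\,d\mu(Z)+O(\eta).
\]
We average over $e$ and use the last property in (A3), together with (A4). This gives $|\E F|\le C\eta$.

\smallskip\noindent
\emph{Step 2: The law of the history.} Let $P$ and $\bar P$ be the laws of the final history for our paths and for the Boltzmann processes. By successive maximal couplings,
\[
\|P-\bar P\|_{TV}\le\eta+\E\sum_{\text{flights read}}\|P(\cdot\,|H)-\bar P(\cdot\,|H)\|_{\ell^1},
\]
where $H$ is the history before the flight in question. By the Markov property, $\bar P(\cdot\,|H)$ is an average of $\Pi(w,\cdot)$ over the velocity cell of that flight. Choose for $A(H,\zeta)$ the sign of $P(\zeta|H)-\bar P(\zeta|H)$. By \eqref{eq:Pi}, the last expectation is at most
\[
\E\sum_{\text{flights read}}[A](H,\xi,w)+CVaT^4 .
\]
By (A2) and Step 1, the flights $(i,n)$ with $0\le n\le T^7$ contribute at most $CKT^7\eta$. Some other flight is read only if a path has more than $T^7$ jumps in $[-L,2T]$, or fewer than $k$ jumps in $[-L,0]$. By (A1), these flights contribute at most $2T^4(C_0KT^{-6}+\eta)$. Hence $\|P-\bar P\|_{TV}\le C/T$.

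\smallskip\noindent
\emph{Step 3: The coupling.} Couple the paths so that the final histories agree with probability at least $1-C/T$. The Boltzmann processes have on average at most $CKT$ flights which start in $[0,T+1]$. Each lasts longer than $L_0$ with probability at most $T^{-20}$, and the velocities have Gaussian tails. So, except with probability $C/T$, the reading stops because all clocks exceed $T$.

On this event, corresponding velocities and initial positions differ by at most $2a$, and corresponding jump times differ by at most $T^4a$. Thus $\int_0^T|v_i-\bar v_i|\,dt\le CVT^8a\le C/T$, which gives (i). The probability that some $\bar v_i$ jumps within $T^4a$ of a given time is at most $CKT^4a$, which gives (ii). \qed

\section{Hard spheres at equilibrium}\label{sec:tools}

\subsection{The model}

We take $\Omega$ to be the phase space, $\mu=\mu_N$, $T$ as in \eqref{eq:T}, and $V=\lceil|\log\eps|\rceil$. Particles $1,\dots,K$ are called \emph{tagged}. We set
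\[
\kappa=\eps^\theta,\qquad\delta=\eps^{1/8}.
\]
We write $X\lc Y$ if $X\le\kappa^{-C}Y$, with $C$ depending only on $k$. The constants are chosen in the following order.
\begin{itemize}
\item The integer $k$ is an absolute constant, fixed after Lemma~\ref{lem:bvp}.
\item The exponent $\theta$ is so small that each of the finitely many factors $\kappa^{-C}$ below is at most $\eps^{-1/500}$.
\item The constant $c$ in \eqref{eq:T} is so small that Lemma~\ref{lem:damage} holds.
\item Finally, $\eps$ is small.
\end{itemize}
Note that $T$, $V$, $L$ and $1/a$ are all $\eps^{-o(1)}$. An event is \emph{negligible} if its probability is $O(\eps^p)$ for every $p$.

We also use systems of $N'$ spheres with $N-4\le N'\le N$. The volume fraction is $O(\eps)$, and this has two standard consequences. First, the marginal of $\mu_{N'}$ on $r$ particles is at most $(1+C\eps)^r$ times the law of $r$ independent particles. Second, given the states of $r\le2$ particles, the others have the law $\mu_{N'-r}$ conditioned on an event of probability $1-O(\eps)$.

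We need two flux formulas, which follow from the invariance of $\mu_{N'}$. A \emph{ray} is a motion $t\mapsto x+tw$. An \emph{entry} is a time at which the centre of a particle crosses into the ball of radius $R$ around $x+tw$; unless stated otherwise, $R=\eps$. The \emph{mark} $(v_*,\omega)$ of the entry records the velocity of that particle and its position $x+tw+R\omega$. The ray does not act on the particles. For a function $g$ of the time and of the state at the entry,
\begin{equation}\label{eq:flux}
\E\sum_{\text{entries}}g=\frac{N'R^2}{\Lambda^3}\int dt\int\lambda_w(dv_*\,d\omega)\;\E\big[g\,\big|\,z_{N'}(t)=(x+tw+R\omega,v_*)\big].
\end{equation}
In particular, a particle with a given state and with speed at most $2V$ collides within a time $t$, forwards or backwards, with probability at most $CVt$. Indeed, its first collision is an entry for its ray in the system of the other particles.

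Next, describe a collision of particle $i$ by its position $x$, its incoming velocity $v$, the partner's state $(x+\eps\omega,v_*)$, and the configuration $Y$ of the other $N-2$ particles. For $g\ge0$ and an interval $I$,
\begin{equation}\label{eq:palm}
\E\sum_{\text{collisions of $i$ in }I}g\le|I|\int g\,d\PP,
\end{equation}
where
\[
d\PP=2\Lambda^{-3}dx\,M(v)\,dv\,\lambda_v(dv_*\,d\omega)\,\mu_{N-2}(dY),
\]
restricted to configurations without overlap. We write $u=v-v_*$ and $u'=v'-v'_*$. In terms of the outgoing velocities, the density $M(v)M(v_*)(u\cdot\omega)_+$ becomes $M(v')M(v'_*)(u'\cdot\omega)_-$.

\subsection{Spreading of a perturbation}

Let $\tau_0>0$ be a small absolute constant. In a given configuration, a set $U$ of particles is \emph{linked} if $U=U_1\cup U_2$ with the following property. Run the dynamics of $U_1$ alone, and that of $U_2$ alone, on $[0,\tau_0]$. Then the collisions of these two dynamics together form a connected graph on $U$. The sets $U_1$ and $U_2$ may overlap, and one of them may be empty.

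\begin{lem}\label{lem:linked}
If $\tau_0$ is small enough, then under $\mu_{N'}$ the existence of a linked set with at least $V^2$ elements is negligible.
\end{lem}

\begin{proof}
Fix $U$ with $|U|=r$, the sets $U_1,U_2$ (at most $3^r$ choices), and the initial velocities, and let $\mathcal E=\sum_{j\in U}|v_j|^2$. Run the two dynamics simultaneously. Keep the $r-1$ collisions which join two components of the graph formed by the earlier collisions. Let $t_1<\dots<t_{r-1}$ be their times and $(a_p,b_p)$ their pairs.

Use as coordinates one initial position and the differences $x_{a_p}(0)-x_{b_p}(0)$. This change of variables preserves volume. Up to time $t_p$, the motion of each of the two components to be joined is determined, up to a translation, by the first $p-1$ differences. Hence the $p$-th difference can be parametrized by $t_p$ and the normal, with volume element at most $\eps^2|v_{a_p}(t_p)-v_{b_p}(t_p)|\,dt_p\,d\omega$.

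Each dynamics conserves energy. So the sum of this relative speed over the pair and over the two dynamics is at most $Cr^{3/2}\mathcal E^{1/2}$. We integrate from $p=r-1$ down to $p=1$, and then over the velocities. This gives
\[
\mu_{N'}(U\text{ is linked})\le C^r\,\frac{(r^2\tau_0\,\eps^2\Lambda^{-3})^{r-1}}{(r-1)!}.
\]
There are at most $N^r/r!$ sets $U$, and $\eps^2\Lambda^{-3}=1/N$. The total is therefore at most $CN(C\tau_0)^{r-1}$. It remains to sum over $r\ge V^2$.
\end{proof}

A system is \emph{tame} on $[t,t+L]$ if all its speeds stay below $V$, and if at the times $t+m\tau_0$ in this interval, $m\in\mathbb N$, it has no linked set with at least $V^2$ elements. By Lemma~\ref{lem:linked}, \eqref{eq:palm} and invariance, failure to be tame is negligible under $\mu_{N'}$. The same holds under any law bounded by $\eps^{-1}\mu_{N'}$, and for the backward evolution.

When two systems are compared, a particle is \emph{damaged} if it belongs to only one of them, or if its two trajectories differ somewhere on the interval considered.

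\begin{lem}\label{lem:damage}
Suppose that two systems are tame on $[t,t+L]$, and that at time $t$ one is obtained from the other by removing at most two particles. If $c$ is small enough, at most $1/\kappa$ particles are damaged on $[t,t+L]$.
\end{lem}

\begin{proof}
Let $m=V^2$. Consider one window of length $\tau_0$, and let $D$ be the set of particles damaged before it. In each system, call \emph{cluster} a connected component of the collision graph of the window. A cluster evolves as if it were alone. It is therefore linked and has fewer than $m$ elements. Let $D^+$ be the union of the clusters, of either system, which meet $D$. Then $|D^+|\le2m|D|$.

The remaining clusters consist of particles which start the window in the same state in both systems. Glue two such clusters whenever they share a particle, and let $U$ be a resulting component. Let $U_1$ and $U_2$ be the unions of its clusters from the first and from the second system. Each $U_j$ evolves as if it were alone. Hence $U$ is linked, and $|U|<m$.

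If $U$ does not meet $D^+$, then $U_1=U_2=U$, and no particle of $U$ is damaged in the window. So at most $2m^2|D|$ particles are damaged at the end of the window. Altogether at most $2(2V^4)^{1+L/\tau_0}$ particles are damaged. Since $L\le C(k+5)\,c\,|\log\eps|/\log|\log\eps|$, this is at most $\eps^{-\theta}$ when $c$ is small.
\end{proof}

\subsection{The law of large numbers for rays}

\begin{defin}\rm
A probability $\pi$ on $\{|w|\le2V\}$ is \emph{spread} if every ball of radius $r$ has measure $\lc\eps^{-1/3}r^2$. A ray issued at time $0$ is \emph{close} to a curve $y(t)$ if
\begin{align*}
&|x+tw-y(t)|\le3\eps&&\text{for some }t\in[\eps^{1/2},2L_0],\\
\text{or}\quad&|x+tw-y(t)|\le10V\eps^{1/2}&&\text{for some }t\in[\eps^{1/12},2L_0].
\end{align*}
The definition for a ray issued at another time, or followed backwards, is analogous. Only the times at which the curve is defined are considered.
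\end{defin}

\begin{lem}\label{lem:tube}
If $\pi$ is spread and $y$ is $V$-Lipschitz, then for each $x$ the set of $w$ whose ray is close to $y$ has $\pi$-measure $\lc\eps^{1/12}$. This remains true if the radii and the time bounds in the definition are changed by constant factors.
\end{lem}

\begin{proof}
Consider a radius $R$ and times $t\ge r$. Cover the time range by $\lc r/R$ intervals of the form $[t,t(1+R/(rV))]$. Suppose that the ray comes within $R$ of $y$ during such an interval. Then $w$ is within $4R/r$ of $(\tilde y-x)/t$, where $\tilde y$ is one of $\lc1$ periodic images of $y(t)$. The measure of these $w$, over all intervals, is $\lc\eps^{-1/3}R/r$. In both cases of the definition, $R/r\lc\eps^{5/12}$.
\end{proof}

Let $g_w(t,v_*,\omega)$ be any measurable function bounded by $1$. Let $X(w)$ be its value at the first entry for the ray $x+tw$, with $X(w)=0$ if there is no entry before $L_0$. The Poisson prediction for $X(w)$ is
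\[
\bar X(w)=\int_0^{L_0}e^{-\nu(w)t}\int g_w\,d\lambda_w\,dt .
\]

\begin{lem}\label{lem:poisson}
Let $N'\in\{N-2,N-1\}$ and let $\pi$ be spread. Under $\mu_{N'}$,
\[
\E\Big|\int(X(w)-\bar X(w))\,\pi(dw)\Big|\lc\eps^{1/24}.
\]
\end{lem}

\begin{proof}
\emph{Step 1: Reduction to a flux estimate.} Let $\mathcal N_w$ be the counting measure of the marked entries, and let $\tau$ be the time of the first one. Put
\[
q_t=\int_t^{L_0}e^{-\nu(w)(s-t)}\int g_w\,d\lambda_w\,ds .
\]
Let $J_t=q_t-\bar X(w)$ for $t<\tau$, and $J_t=X(w)-\bar X(w)$ for $t\ge\tau$. Then $|J_t|\le2$, $J_{L_0}=X(w)-\bar X(w)$, and pathwise
\[
J_t=\int_0^t\!\!\int\mathbf 1_{\tau\ge s}\,(g_w-q_s)\,(d\mathcal N_w-d\lambda_w\,ds).
\]
Define $J'$ in the same way for a second velocity $w'\ne w$. Almost surely the two rays have no simultaneous entries. So $J_{L_0}J'_{L_0}$ is the sum of two symmetric terms of the form
\[
\int_0^{L_0}\!\!\int G_s\,(d\mathcal N_w-d\lambda_w\,ds).
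\]
Here $|G_s|\le4$, and $G_s$ depends only on the mark and on the entries for the two rays before time $s$. We show that the expectation of this term, averaged over $\pi\otimes\pi$, is $\lc\eps^{1/12}$. The lemma then follows from the Cauchy--Schwarz inequality.

By \eqref{eq:flux}, we must compare $\E G_s$ with the expectation of $G_s$ given that particle $N'$ enters the first ball at time $s$. The times $s\le\eps^{1/12}$ contribute $\lc\eps^{1/12}$, so we assume $s>\eps^{1/12}$. In both expectations, remove particle $N'$ at time $s$ and run the remaining system backwards. In both cases that system has the law $\mu_{N'-1}$, up to $O(\eps)$ in total variation. It is therefore enough to show that the removal rarely changes the entries before time $s$.

Let $D$ be the family of trajectories, in the two backward evolutions, of the damaged particles. By translation invariance we may take $x$ uniformly distributed. In both cases the law of the state at time $s$ is then $\lc\mu_{N'}$, outside a negligible event. By Lemma~\ref{lem:damage}, we may assume that $D$ consists of at most $2/\kappa$ curves, each $V$-Lipschitz.

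\smallskip\noindent
\emph{Step 2: The unconditioned case.} Here $x$ is independent of $D$. The probability that one of the two rays comes within $\eps$ of $D$ is $\lc\eps^2$.

\smallskip\noindent
\emph{Step 3: The conditioned case.} Use as a variable the position $y$ of particle $N'$ at time $s$, so that $x=y-\eps\omega-sw$. Then $D$ does not depend on $w$, $w'$ or $\omega$. We bound the density of $\lambda_w$ by $CV(1+|v_*|)M(v_*)$.

Follow the first ray backwards from $y-\eps\omega$. By Lemma~\ref{lem:tube} it is not close to $D$, except for a set of $w$ of measure $\lc\eps^{1/12}$. Except with probability $\lc\eps^{1/2}$, particle $N'$ has no collision in $[s-\eps^{1/2},s]$. On that interval it is then the only damaged particle, and it has no entry before time $s$. So the entries for the first ray are unchanged. Moreover, at time $0$ every curve of $D$ is at distance more than $10V\eps^{1/2}$ from $x$.

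Now fix $w$, and hence $x$. The second ray stays away from $D$ until time $\eps^{1/2}$. By Lemma~\ref{lem:tube} it is not close to $D$ afterwards, except for a set of $w'$ of measure $\lc\eps^{1/12}$. So its entries are unchanged as well.
\end{proof}

\subsection{Test particles}

A \emph{background} is a finite family of piecewise linear trajectories with speeds at most $V$. A \emph{test particle} flies straight until a background particle enters the ball of radius $\eps$ around it. Its velocity then jumps by \eqref{eq:rule}, while the background is not affected. During a time $\kappa$ after a collision, the test particle ignores its last partner.

A test particle always starts from a collision, and we number its flights from $0$. The two \emph{normals} of a flight are the unit vectors $\omega$ and $u'/|u'|$ of the collision at which it starts.

\begin{defin}\rm
A flight of a test particle is \emph{regular} if the following conditions hold.
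\begin{itemize}
\item[(R1)] Its speed is at most $V$, and its duration lies in $[2\kappa,L_0)$.
\item[(R2)] At the collision which ends it, $u\cdot\omega\ge\kappa$, and $|u\cdot\mathbf n|\ge\kappa$ for both normals $\mathbf n$ of the flight. The new partner has no collision in the background within a time $\kappa$ of this collision.
\item[(R3)] No background particle is within $\eps(1+\kappa)$ of the test particle during the flight, except possibly the last partner during the first $\kappa/2$ units of time, and the new partner during the last $\kappa/2$.
\end{itemize}
\end{defin}

The next lemma says that each regular collision multiplies a two-dimensional perturbation by about $1/\eps$.

\begin{lem}\label{lem:expand}
Let $1\le p\le k$ and $\delta_q=\delta\eps^{p-q}$. For $e\in\DD$, consider a test particle with state $(y_0(e),w_0(e))$ at time $t_0$, in a background $B(e)$. Suppose that for $e=0$ the flights $0,\dots,p-1$ are regular, and end at times $t_1,\dots,t_p$ with partners $j_1,\dots,j_p$. Let $(y^*_q(e),v^*_q(e))$ be the state of $j_q$ at time $t_q$ in $B(e)$. Assume:
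\begin{itemize}
\item[(a)] the positions in $B(e)$ and $B(0)$ differ by at most $\eps^2$, and $j_q$ has no collision in $B(e)$ during $[t_q-3\kappa/4,t_q+3\kappa/4]$;
\item[(b)] the maps $y_0,w_0,y^*_q,v^*_q$ are $C^2$, with second derivatives $\lc\delta\delta_0$;
\item[(c)] for one of the normals $\mathbf n$ of flight $0$, there is a linear map $S_0:\R^2\to\mathbf n^\perp$ with $\delta_0|e|\lc|S_0e|\lc\delta_0|e|$, such that at $e=0$
\[
|Dw_0-S_0|+|Dy_0|+|Dy_q^*|+|Dv^*_q|\lc\eps^{1/10}\delta_0 .
\]
\end{itemize}
Then for every $e\in\DD$ the first $p$ partners are $j_1,\dots,j_p$. Up to the $p$-th collision, the positions, the collision times and the velocities of the flights $0,\dots,p-1$ differ from those at $e=0$ by $\lc\eps\delta$. If $\Phi(e)$ denotes either the normal $\omega$ or the outgoing velocity at the $p$-th collision, then
\begin{equation}\label{eq:expand}
\delta|e|\lc|D\Phi(0)e|\lc\delta|e|,\qquad|D^2\Phi|\lc\delta^2 .
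\end{equation}
\end{lem}

\begin{proof}
We first impose the partners $j_1,\dots,j_p$. Let $w_q(e)$ be the velocity of flight $q$, and let $y_q(e)$ be the position at time $t_q$ on the straight line carrying this flight. We show by induction that $(y_q,w_q)$ satisfies (b) and (c), with $\delta_q$ in place of $\delta_0$ and with some linear map $S_q$.

Put $\tau=t_{q+1}-t_q$, $u=w_q-v^*_{q+1}$ and $X=(y^*_{q+1}-y_q-\tau w_q)/\eps$. The next collision occurs at time $t_{q+1}+\eps\sigma$ and has normal $\omega=X-\sigma u$, where $\sigma$ is determined by $|\omega|=1$ and $u\cdot\omega>0$. Then
\[
w_{q+1}=w_q-(u\cdot\omega)\omega,\qquad y_{q+1}=y_q+\tau w_q+\eps\sigma(w_q-w_{q+1}).
\]
At $e=0$ we have $\sigma=0$ and $u\cdot\omega\ge\kappa$. So $\sigma$ and $\omega$ are smooth functions of $(X,u)$ on a neighbourhood of size $\kappa^C$, with first and second derivatives $\lc1$. The pair $(X,u)$ varies by $\lc\delta_{q+1}\le\delta$, so it stays in this neighbourhood. The chain rule now gives the upper bounds
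\[
|D\omega|+|Dw_{q+1}|\lc\delta_{q+1},\qquad|Dy_{q+1}|\lc\eps\delta_{q+1},
\]
and it shows that all second derivatives are $\lc\delta\delta_{q+1}$.

For the lower bounds, let a dot denote the derivative at $e=0$ in a unit direction $e$. Then $\dot X=-\tau S_qe/\eps$, up to an error $\lc\eps^{1/10}\delta_{q+1}$. The vector $S_qe$ lies in $\mathbf n^\perp$, and $|u\cdot\mathbf n|\ge\kappa$. Hence the component of $\dot X$ orthogonal to $u$ has size at least $\kappa^C\delta_{q+1}$. Since $\dot\omega=\dot X-\dot\sigma u$, the same lower bound holds for $|\dot\omega|$. Finally, up to an error $\lc\delta_q$, the derivative $\dot w_{q+1}$ equals
\[
S_{q+1}e:=-(u\cdot\dot\omega)\,\omega-(u\cdot\omega)\,\dot\omega .
\]
This vector is orthogonal to $u'=u-2(u\cdot\omega)\omega$, and its norm is at least $\kappa|\dot\omega|$. This completes the induction and proves \eqref{eq:expand}.

Up to the $p$-th collision, the trajectory moves by $\lc\delta_{p-1}=\eps\delta$, which is much smaller than $\eps\kappa$. By (a) and (R3), no other collision occurs. So the imposed partners are the actual ones.
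\end{proof}

By \eqref{eq:expand}, $\Phi$ is an embedding of $\DD$ with almost constant derivative. In particular, the image of the uniform law on $\DD$ under the outgoing velocity is spread.

\subsection{Good collisions}

Consider a collision $\mathsf c$ of particle $i$ with a partner $j$, at time $t_{\mathsf c}$. We associate with it three hard sphere systems, run on $[t_{\mathsf c},t_{\mathsf c}+L]$:
\begin{itemize}
\item $Y_{\mathsf c}$ consists of all particles except $i$ and $j$;
\item $Y_{\mathsf c}^+$ consists of $Y_{\mathsf c}$ and of particle $j$ with its outgoing velocity;
\item $Y_{\mathsf c}^-$ consists of $Y_{\mathsf c}$ and of particle $j$ with its incoming velocity.
\end{itemize}
Each of them is a background for the test particle which starts from the outgoing state of $i$, with last partner $j$. Let $D^\pm_{\mathsf c}$ be the family of trajectories, in $Y_{\mathsf c}$ and in $Y^\pm_{\mathsf c}$, of the particles damaged between these two systems. If $\mathsf c'$ is the next collision of $i$, then
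\begin{equation}\label{eq:chain}
Y^+_{\mathsf c}=Y^-_{\mathsf c'}\qquad\text{from time }t_{\mathsf c'}\text{ on.}
\end{equation}

Partition $\mathbb S^2$ into \emph{caps} $\Gamma$, with diameter comparable to $\eps^{1/6}$ and area comparable to $\eps^{1/3}$. Put $w(\omega)=v-(u\cdot\omega)\omega$, where $v$ and $u$ are the incoming data of $\mathsf c$. Consider the ray issued from the position of $i$ at $\mathsf c$ with velocity $w(\omega)$. Let $\xi_{\mathsf c}(\omega)$ be the cell of the outcome given by its first entry in $Y_{\mathsf c}$. With $\delta_+=\eps^{-1/500}\delta$, define
\[
R_{\mathsf c}=\delta_+^{-2}\sum_\Gamma|\Gamma|\sum_{\zeta\ne*}\Big|\avg_{\omega\in\Gamma}\big(\mathbf 1_{\xi_{\mathsf c}(\omega)=\zeta}-\Pi(w(\omega),\zeta)\big)\Big| .
\]
The first sum runs over the caps which are contained in $\{u\cdot\omega\ge\kappa/4\}$ and lie within distance $\delta_+$ of the actual normal of $\mathsf c$.

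\begin{defin}\rm
The collision $\mathsf c$ is \emph{good} if the following conditions hold.
\begin{itemize}
\item[(G1)] The incoming and outgoing speeds are at most $V$. We have $u\cdot\omega\ge\kappa$ and $|u'_3|\ge\kappa|u'|$. The velocity $v'$ is at distance at least $\kappa$ from the faces of the cells. Neither $i$ nor $j$ collided during the preceding time $\kappa$, and $j$ has no collision in $Y_{\mathsf c}^\pm$ during the following time $\kappa$. The three systems are tame.
\item[(G2)] Flight $0$ of the test particle in $Y_{\mathsf c}$ is regular, and its duration is at distance at least $\kappa$ from $a\Z$.
\item[(G3)] For each sign, each $B\in\{Y_{\mathsf c},Y^\pm_{\mathsf c}\}$ and each $0\le p\le k$: if the flights $0,\dots,p-1$ of the test particle in $B$ are regular, then the ray carrying flight $p$ is close to no curve of $D_{\mathsf c}^\pm$.
\item[(G4)] $R_{\mathsf c}\le\eps^{1/30}$.
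\end{itemize}
\end{defin}

\begin{lem}\label{lem:good}
$\PP(\mathsf c\text{ is not good})\le T^{-19}$.
\end{lem}

\begin{proof}
Every positive power of $\eps$ is much smaller than $T^{-20}$.

\smallskip\noindent
\emph{Condition} (G1). Outside a negligible set, the laws of $Y_{\mathsf c}$ and $Y_{\mathsf c}^\pm$ under $\PP$ are bounded by $CV$ times the Gibbs measures. This gives tameness. By the formula for $\PP$ and by \eqref{eq:flux}, the other conditions fail on a set of measure at most $\eps^{-o(1)}\kappa$. From now on we assume (G1).

\smallskip\noindent
\emph{Condition} (G2). Apply \eqref{eq:flux} in $Y_{\mathsf c}$, with $R=\eps(1+\kappa)$, on a time interval of length $L_0$. Call an entry bad in each of the following cases:
\begin{itemize}
\item $|u|\le\kappa^{1/2}$, or $|u\cdot\mathbf n|\le\kappa$ for one of the two normals;
\item the impact parameter exceeds $\eps(1-\kappa)$;
\item the entering particle collides within a time $2\kappa$, before or after;
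\item another particle is within distance $\eps^{3/4}$;
\item the time elapsed since $\mathsf c$ is less than $2\kappa$, or is within $2\kappa$ of $a\Z$.
\end{itemize}
The mean number of bad entries is at most $\eps^{-o(1)}\kappa$. The larger ball initially contains a particle with probability $O(\eps)$.

Suppose that neither happens. Then the first particle to enter the larger ball reaches distance $\eps$ within a time $2\eps\kappa^{-1/2}$, with $u\cdot\omega\ge\kappa$, and before any other particle enters. This gives (G2), except for the upper bound on the duration.

For that bound, note that on a cap contained in $\{u\cdot\omega\ge\kappa/4\}$ the map $\omega\mapsto w(\omega)$ is bi-Lipschitz with constants $\lc1$. So it sends the uniform law on the cap to a spread measure. Apply Lemma~\ref{lem:poisson} with $g=1$ on each such cap. The absence of an entry before $L_0$ then has $\PP$-measure at most $CV(e^{-\nu_0L_0}+\eps^{1/30})\le CVT^{-20}$.

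\smallskip\noindent
\emph{Condition} (G4). Apply Lemma~\ref{lem:poisson} to each cap and each cell. There are $\eps^{-o(1)}$ cells. Under $\PP$, the actual normal lies within $\delta_+$ of a given cap with weight at most $CV\delta_+^2$. Hence $\int R_{\mathsf c}\,d\PP\lc\eps^{1/24}$, and Markov's inequality applies.

\smallskip\noindent
\emph{Condition} (G3). Fix the sign. Fix $Y_{\mathsf c}$, the normal $\omega$, and the state of $j$ in $Y^\pm_{\mathsf c}$. This fixes both backgrounds, the family $D^\pm_{\mathsf c}$ and the starting point of the test particle. By Lemma~\ref{lem:damage}, $D^\pm_{\mathsf c}$ has at most $2/\kappa$ curves.

For the sign $+$, the velocity $v'$ has a density at most $CV$ in $\R^3$, and we slice it by planes orthogonal to $\omega$. For the sign $-$, the velocity $v'$ lies in the plane $v_*+\omega^\perp$, and it has a density at most $CV$ there. So it suffices to show that, in a plane orthogonal to $\omega$, the velocities $|v'|\le V$ which violate (G3) for given $B$ and $p$ have area $\lc\eps^{1/12}$.

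For $p=0$ this is Lemma~\ref{lem:tube}. For $p\ge1$, consider the set of velocities for which the flights $0,\dots,p-1$ are regular. Cover it by discs of radius $\delta\eps^p$, centred in this set and with bounded overlap. Lemma~\ref{lem:expand} applies on each disc, with a fixed background. The starting point and the starting time of flight $p$ vary by $\lc\eps\delta$, and its velocity has a spread law. By Lemma~\ref{lem:tube}, the fraction of the disc on which the ray is close to $D^\pm_{\mathsf c}$ is $\lc\eps^{1/12}$. It remains to sum over the discs.
\end{proof}

\begin{lem}\label{lem:test}
Suppose that all the collisions of particle $i$ in $[t_{\mathsf c},t_{\mathsf c}+L]$ are good. Then its $k+1$ flights following $\mathsf c$ are those of the test particle in $Y_{\mathsf c}$, and they are regular.
\end{lem}

\begin{proof}
\emph{Step 1: Changing the background.} Let $\mathsf c$ be good, and let $B,B'$ be the systems $Y_{\mathsf c},Y_{\mathsf c}^\pm$ in either order. We claim that if the first $r\le k+1$ flights in $B$ are regular, then they are also the first $r$ flights in $B'$, and they are regular there.

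By (G3), each of these flights stays at distance more than $3\eps$ from $D^\pm_{\mathsf c}$ after its first $\eps^{1/2}$ units of time. It also ends at distance more than $10V\eps^{1/2}$ from $D^\pm_{\mathsf c}$. The second fact covers the first $\eps^{1/2}$ units of time of the next flight. At the beginning of flight $0$, the two backgrounds differ only by particle $j$, by (G1), and $j$ is ignored. So no partner is damaged, and (R1)--(R3) hold in $B'$. This proves the claim.

\smallskip\noindent
\emph{Step 2: Induction.} We prove the statement for $r$ flights by induction on $r$. The true flight following $\mathsf c$ is flight $0$ in $Y_{\mathsf c}^+$, because $j$ recedes freely while it is ignored. By (G2) and Step 1, this flight is regular and is also flight $0$ in $Y_{\mathsf c}$. This is the case $r=1$.

Let $\mathsf c'$ be the next collision. By induction, the $r-1$ true flights following $\mathsf c'$ are regular flights in $Y_{\mathsf c'}$. By Step 1, they are regular flights in $Y^-_{\mathsf c'}$. By \eqref{eq:chain}, the $r$ true flights following $\mathsf c$ are then regular flights in $Y_{\mathsf c}^+$. By Step 1 again, they are regular flights in $Y_{\mathsf c}$.
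\end{proof}

\section{Proof of the assumptions for hard spheres}\label{sec:HS}

\subsection{Statement of the result}

\begin{theo}\label{theo:HS}
For suitable absolute constants $k,\theta,c$ and for $\eps$ small, the tagged particles satisfy {\rm(A1)--(A4)} with an absolute constant $C_0$ and with $\eta=T^{-16}$.
\end{theo}

Together with Theorem~\ref{theo:abstract}, this proves Theorem~\ref{theo:main}.

\subsection{The event $\GG$}

Let $s$ and $\Delta$ be powers of $1/2$ comparable to $\eps^{1/4}$ and $\eps^{40}$, and let $\rho=\eps^{100}$. The elements of $\Delta\Z$ are called \emph{grid times}. The \emph{release time} of a collision $\mathsf c$ is the multiple of $s$ in $[t_{\mathsf c}+s,t_{\mathsf c}+2s)$.

A configuration is \emph{clean} if all speeds are at most $V$, at most one pair is at distance less than $\eps+4V\Delta$, and this pair, if it exists, satisfies the following conditions. Its relative speed is at least $\rho$. Under free motion, its distance at time $0$, its distance at time $\Delta$ and its impact parameter all differ from $\eps$ by at least $\rho$. By the bound on marginals,
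\begin{equation}\label{eq:clean}
\mu_{N'}(\text{not clean})\le CN^4V^2\Delta^2+CN^2\rho .
\end{equation}

From a clean configuration, the flow $F$ over a time $\Delta$ involves at most one collision. This collision has $u\cdot\omega\ge\rho^2$, and it occurs at a time at least $\rho^2$ from both ends of the step. Hence there is an absolute constant $C$ such that, on the ball of radius $\rho^C$ around a clean configuration, $F$ is given by a single smooth formula whose first two derivatives are at most $\rho^{-C}$. The same bound holds for the collision time.

Let $\GG$ be the event on which the following conditions hold.
\begin{itemize}
\item[(1)] All collisions of tagged particles in $[-L,2T]$ are good. Each tagged particle collides in $[-L,-L+L_0]$, and does not collide in $[-\kappa,\kappa]$. Its state at time $0$ and the duration of its first flight are at distance at least $\kappa$ from the faces of the cells.
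\item[(2)] The system is clean at all grid times in $[-L,2T]$. For every $t\in s\Z\cap[-L,2T+1]$, every tagged $i$ and every $j\ne i$, the system obtained by removing $i$ and $j$ at time $t$ is clean at all grid times of $[t,t+L]$. Both this system and the full one are tame on $[t,t+L]$.
\item[(3)] Let a tagged particle $i$ collide with $j$ in $[-L,2T]$, and let $t$ be the release time. Then the removal of $i$ and $j$ at time $t$ damages no tagged particle other than $i$ on $[t,t+L]$.
\end{itemize}

We claim that
\begin{equation}\label{eq:G}
\mu_N(\GG^c)\le CT^{-17}.
\end{equation}
By \eqref{eq:palm} and Lemma~\ref{lem:good}, some tagged collision fails to be good with probability at most $CKT\cdot T^{-19}$. Apply Lemma~\ref{lem:poisson}, with $\pi$ the Maxwellian restricted to $|w|\le V$, to the system without particle $i$. It shows that $i$ has no collision in $[-L,-L+L_0]$ with probability at most $2T^{-20}$. The rest of (1) fails with probability at most $\eps^{-o(1)}\kappa$, by \eqref{eq:flux} and \eqref{eq:palm}.

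Condition (2) fails with probability at most $\eps$, by \eqref{eq:clean}, $N\le\eps^{-5}$ and a union bound. For (3), fix $i$. When the systems are tame, each removal damages at most $1/\kappa$ particles. The labels other than $i$ are exchangeable. So (3) fails, while (2) holds, with probability at most $CK^2T/(\kappa N)$. This proves \eqref{eq:G}.

\subsection{Proof of (A1) and (A2)}

The mean number of collisions is bounded by \eqref{eq:palm}. On $\GG$, the time between consecutive collisions of a tagged particle in $[-L,2T]$ is less than $L_0$, by Lemma~\ref{lem:test} and its proof. So there are at least $k$ collisions in $[-L,0]$. The law of the $K$ initial states is within $CK\eps$ of the product law. This proves (A1).

For (A2), let $Y$ be the system obtained by removing $i$ at time $0$. The first collision of $i$ is the first entry for its ray in $Y$. By Lemma~\ref{lem:damage} and exchangeability, the removal damages another tagged particle on $[0,L]$ with probability at most $CK/(\kappa N)$. Up to this error, $H_{i,0}$ can be replaced by a function of $Y$ and of the cell of $z_i(0)$. Up to $O(\eps)$, the state $z_i(0)$ is independent of $Y$, and $Y$ has the law $\mu_{N-1}$. The Maxwellian conditioned on a velocity cell is spread. We apply Lemma~\ref{lem:poisson} to each of the $\eps^{-o(1)}$ outcome cells, and obtain (A2) with an error $\lc\eps^{1/24}$.

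\subsection{A boundary value problem}

Let a dot denote the derivative along a one-parameter family of orbits. We use the quadratic form $Q=\sum_j\dot x_j\cdot\dot v_j$. During free flight, $dQ/dt=|\dot v|^2$, where $|\cdot|$ is the Euclidean norm on all particles together.

Consider a collision of particles $i$ and $j$ at time $t_{\mathsf c}$. Put $r=x_i-x_j$, so that $r=-\eps\omega$ at contact, and let $\mathcal R$ be the reflection in the plane $\omega^\perp$. Before and after the collision,
\begin{equation}\label{eq:jacobi}
\begin{gathered}
\dot r^-=-\eps\dot\omega-u\,\dot t_{\mathsf c},\qquad\dot r^+=-\eps\dot\omega-u'\,\dot t_{\mathsf c}=\mathcal R\dot r^-,\\
\dot u'=\mathcal R\dot u-2\big[(u\cdot\dot\omega)\omega+(u\cdot\omega)\dot\omega\big].
\end{gathered}
\end{equation}
The bracket is orthogonal to $u'$, and the centre of mass is not affected. Hence
\begin{equation}\label{eq:mono}
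|\dot x^+|=|\dot x^-|,\qquad Q^+-Q^-=\eps\,(u\cdot\omega)\,|\dot\omega|^2\ge0 .
\end{equation}

Fix $Z\in\GG$ and a collision $\mathsf c_0$ of a tagged particle $i$ with a partner $j$, at a time $t_0\in[-(k+1)L_0,T+1]$. Let $t$ be its release time. The \emph{released orbit} follows the full system on $[-L,t]$, and the system without $i$ and $j$ on $[t,t+L]$. By (G1) and (G2), $i$ and $j$ have no collision in $(t_0,t]$. So, from time $t_0$ on, the other particles form the system $Y_{\mathsf c_0}$.

The \emph{boundary data} of the released orbit are the following positions: those of all particles at time $-L$, those of $i$ and $j$ at time $t$, and those of the remaining particles at time $t+L$. They define a map $\mathcal B$ from the state at time $-L$ to $\T^{2N}$. Both spaces have dimension $6N$.

\begin{lem}\label{lem:bvp}
There is an absolute constant $C_1$ such that the following holds for $0<h\le\rho^{2C_1}$. For each $e\in\DD$, there is a released orbit whose boundary data are those of $Z$, except that $x_i(t)$ is shifted by $(he,0)\in\R^3$. It has the following properties.
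\begin{itemize}
\item[(a)] It has the same collisions as $Z$, in the same steps of the grid.
\item[(b)] Its states at grid times and its collision times are $C^2$ in $e$. Their first derivatives are at most $\rho^{-C_1}h$, and their second derivatives are at most $\rho^{-C_1}h^2$.
\item[(c)] It is the only released orbit with these boundary data whose states at grid times lie within $\rho^{C_1}$ of those of $Z$.
\item[(d)] Locally, the map from $Z$ to this orbit, read at time $-L$, is a diffeomorphism which multiplies $\mu_N$ by a factor $1+O(\rho^{-C_1}h)$.
\end{itemize}
\end{lem}

\begin{proof}
In this proof $C$ denotes absolute constants. Let $\mathbf z=(Z^0,\dots,Z^{m_1})$ be the states of the released orbit at the grid times. They satisfy $Z^{m+1}=F_m(Z^m)$, where $F_m$ is the flow over one step, preceded at time $t$ by the removal of $i$ and $j$. Consider the map
\[
\MM(\mathbf z)=\big((Z^{m+1}-F_m(Z^m))_{m<m_1},\ \text{boundary positions}\big).
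\]
It acts between spaces of the same dimension, which is at most $\rho^{-1}$. All the states are clean. So $\MM$ is $C^2$ on a ball of radius $\rho^C$, with derivatives at most $\rho^{-C}$.

We claim that $\|D\MM^{-1}\|\le\rho^{-C}$. Let $D\MM\,\dot{\mathbf z}=\mathbf r$. The linearized flow over one step increases $Q$ by at least $\frac12\rho^2$ times the sum of the values of $|\dot v|^2$ at the two ends of the step. This follows from \eqref{eq:mono}, because a collision is at least $\rho^2$ away from both ends.

Sum these inequalities over the steps. Every remaining term contains a component of $\mathbf r$. Indeed, such a term comes from a defect in the linearized equation, from $Q$ at one of the two end times, or from the part of $Q$ removed at time $t$. Therefore
\[
\sum_m|\dot v^m|^2\le\rho^{-C}\,|\mathbf r|\,(|\dot{\mathbf z}|+|\mathbf r|).
\]
By the first identity in \eqref{eq:mono}, we also have
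\[
\max_m|\dot x^m|\le\rho^{-C}|\mathbf r|+2\Delta\sum_m|\dot v^m| .
\]
Together these give $|\dot{\mathbf z}|\le\rho^{-C}|\mathbf r|$, as claimed. The inverse function theorem now yields (a), (b) and (c).

For (d), eliminate $Z^1,\dots,Z^{m_1}$ successively. This shows that $|\det D\MM|=|\det D\mathcal B|$. The bounds on $D\MM^{-1}$ and $D^2\MM$ show that $\log|\det D\MM|$ is $\rho^{-C}$-Lipschitz in $\mathbf z$. Our map is a translation in the coordinates $\mathcal B$, so its Jacobian is $1+O(\rho^{-C}h)$. The Gaussian factor in $\mu_N$ changes by a factor of the same form.
\end{proof}

We now fix $k$ and $h$. Let $k$ be an integer with $\eps^k\le\rho^{3C_1}$, which is a condition independent of $\eps$, and put
\[
\delta_0=\delta\eps^k,\qquad h=s\,\delta_0 .
\]
Let $B(e)$ be the background formed by the particles other than $i$ and $j$ in the orbit of Lemma~\ref{lem:bvp}. Let $(y_0(e),w_0(e))$ describe the outgoing line of $i$ at time $t_0$.

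\begin{lem}\label{lem:release}
This family satisfies the assumptions of Lemma~\ref{lem:expand} with $p=k$.
\end{lem}

\begin{proof}
The flights at $e=0$ are regular, by Lemma~\ref{lem:test}. Assumptions (a) and (b) follow from Lemma~\ref{lem:bvp}, since $\rho^{-C_1}h\le\eps^2$. For (c) we need a finer estimate, which shows that the velocity of $i$ moves much more than everything else.

Differentiate at $e=0$ in a unit direction $e$, and identify $e$ with $(e,0)\in\R^3$. Among the boundary data, only $x_i(t)$ moves. So \eqref{eq:mono} gives
\[
E:=\int|\dot v|^2\,dt+\sum_{\text{collisions}}\eps(u\cdot\omega)|\dot\omega|^2=he\cdot\dot w_0 ,
\]
where the integral and the sum run over the whole released orbit. We have $\dot x=0$ at time $-L$, and $|\dot x|$ is continuous at collisions. Hence $|\dot x|\le(4TE)^{1/2}$ at all times. Any flight of duration at least $\kappa$ has $|\dot v|\le(E/\kappa)^{1/2}$. This applies to the incoming flights of $i$ and $j$ at $\mathsf c_0$, and to those of the later partners $j_q$. At $\mathsf c_0$ we also have $|\eps\dot\omega|\le(\eps E/\kappa)^{1/2}$.

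Put $s'=t-t_0\in[s,2s)$. By \eqref{eq:jacobi},
\[
he=\dot r(t)=-\eps\dot\omega-u'\,\dot t_{\mathsf c_0}+s'\dot u' .
\]
Let $e_\perp$ be the projection of $e$ on $(u')^\perp$. The component of $\dot u'$ orthogonal to $u'$ equals $he_\perp/s'$, up to an error $\lc(\eps E)^{1/2}/s\le E^{1/2}$. Since $|u'|=|u|$, its component along $u'$ is controlled by the incoming velocities. By conservation of momentum, so is the variation of the centre of mass velocity. Therefore
\[
\Big|\dot w_0-\frac{he_\perp}{2s'}\Big|\lc E^{1/2}.
\]
Inserting this in the formula for $E$ gives $E\lc h^2/s$, that is, $E^{1/2}\lc s^{1/2}\delta_0\le C\eps^{1/8}\delta_0$. Finally, $|e_\perp|\ge\kappa$, because $|u'_3|\ge\kappa|u'|$. So (c) holds with $S_0e=he_\perp/(2s')$ and $\mathbf n=u'/|u'|$.
\end{proof}

\subsection{Proof of (A3)}

Fix $i$ and $n$. For $Z\in\GG$, let $\mathsf c_0$ be the $n$-th collision of $i$ after time $-L$, and let $\mathsf c_1,\dots,\mathsf c_k$ be the next ones. If $t_{\mathsf c_0}\notin[-(k+1)L_0,T+1]$, then $H_{i,n}=\dagger$, and we put $\Theta_eZ=Z$. Otherwise, let $\Theta_eZ$ be the orbit of the full system whose state at time $-L$ is given by Lemma~\ref{lem:bvp}.

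\smallskip\noindent
\emph{Injectivity and measure.} By Lemma~\ref{lem:bvp}(a), the $n$-th collision of $i$ in $\Theta_eZ$ has the same partner and lies in the same step of the grid as in $Z$. So $\Theta_eZ$ determines which of the two cases occurs, as well as $j$ and $t$. Two preimages of the same point then have the same boundary data, and their released orbits are within $2\rho^{-C_1}h$ of each other. By Lemma~\ref{lem:bvp}(c), they coincide. Thus $\Theta_e$ is injective. By Lemma~\ref{lem:bvp}(d), it changes measures by a factor $1+O(\eps)$.

\smallskip\noindent
\emph{The history.} Suppose that $Z$ and $\Theta_eZ$ both belong to $\GG$, and that we are in the second case. Up to time $t$, the two orbits are compared by Lemma~\ref{lem:bvp}.

By Lemma~\ref{lem:test}, during the next $k+1$ flights particle $i$ is the test particle in $B(0)$ for $Z$, and in $B(e)$ for $\Theta_eZ$. By Lemmas~\ref{lem:expand} and~\ref{lem:release}, its positions, collision times and velocities up to $\mathsf c_k$, including the outgoing velocity at $\mathsf c_k$, change by $\lc\delta$.

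By condition (3) in the definition of $\GG$, the other tagged particles follow their trajectories in $B(0)$ and $B(e)$ up to time $t+L$. Their data therefore change by at most $C\eps^2$.

By Section~\ref{sec:hist}, any flight of another particle which is read before flight $(i,n)$ ends before $t_{\mathsf c_k}+1+L_0\le t+L$. In $Z$, all these data are at distance at least $\kappa$ from the faces of the cells, and no tagged collision is within $\kappa$ of time $0$. Since $\delta\ll\kappa^C$, the reading proceeds identically for $Z$ and $\Theta_eZ$, until it stops or reaches flight $(i,n)$. This proves (A3).

\subsection{Proof of (A4)}

Let $Z\in\GG$ with $H=H_{i,n}(Z)\ne\dagger$, and write $\mathsf c=\mathsf c_k$. Let $\omega(e)$ be the normal at the $k$-th collision of the test particle in $B(e)$. The \emph{ideal ray} of parameter $e$ starts at the time and the place of the unperturbed collision $\mathsf c$, with velocity $w(\omega(e))$. By Lemma~\ref{lem:expand}, it stays within $\lc\eps\delta$ of the ray carrying flight $k$ in $B(e)$, for a time $2L_0$. The two velocities also differ by $\lc\eps\delta$.

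\smallskip\noindent
\emph{Step 1: Identification of the outcome.} Let
\[
D'=\bigcup_{q<k}\big(D^+_{\mathsf c_q}\cup D^-_{\mathsf c_q}\big),\qquad D=D'\cup D^-_{\mathsf c}.
\]
This family has $\lc1$ curves and does not depend on $e$. By \eqref{eq:chain}, the backgrounds $B(0)=Y_{\mathsf c_0}$ and $Y^-_{\mathsf c}$ differ only by curves of $D'$. The backgrounds $Y_{\mathsf c_0}$ and $Y_{\mathsf c}$ differ only by curves of $D$. The law of $w(\omega(e))$ is spread. So, by Lemma~\ref{lem:tube}, the ideal ray is close to $D$ only for a fraction $\lc\eps^{1/12}$ of the disc.

Take any other $e$ such that $\Theta_eZ\in\GG$. We claim that
\begin{equation}\label{eq:ident}
\xi_{i,n}(\Theta_eZ)=\xi_{\mathsf c}(\omega(e)).
\end{equation}
Flight $(i,n)$ of $\Theta_eZ$ is a regular flight in $B(e)$, and its outcome is at distance at least $\kappa$ from the faces of the cells. The margin $\eps\kappa$ in (R3) is much larger than the distance between the two rays, and than the distance between $B(e)$ and $B(0)$. So the ideal ray has the same first entry in $B(0)$, the last partner being ignored. By (R2), the outcome changes by $\lc\delta$, and it stays in the same cell.

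It remains to pass from $B(0)$ to $Y_{\mathsf c}$. After its first $\eps^{1/2}$ units of time, the ideal ray stays away from $D$. By (G3) at the collisions $\mathsf c_q$, $q<k$, applied to the true flight which ends at $\mathsf c$, the ray starts at distance more than $10V\eps^{1/2}$ from $D'$. So it also stays away from $D'$ during the first $\eps^{1/2}$ units of time. During that time $Y^-_{\mathsf c}$ and $Y_{\mathsf c}$ differ only by the last partner, by (G1). The first entry in $Y_{\mathsf c}$ is therefore the same as in $B(0)$, and \eqref{eq:ident} follows.

\smallskip\noindent
\emph{Step 2: Averaging.} Put $G(\omega)=[A](H,\xi_{\mathsf c}(\omega),w(\omega))$, so that $|G|\le2$. By Step 1 and \eqref{eq:Pi}, the left-hand side of (A4) is at most
\[
\Big|\avg_{e\in\DD}G(\omega(e))\Big|+2\avg_{e\in\DD}\mathbf 1_{\GG^c}(\Theta_eZ)+\eps^{1/15}.
\]
By \eqref{eq:expand}, the law of $\omega(e)$ is supported within $\delta_+$ of the actual normal of $\mathsf c$. Its density is $\lc\delta^{-2}$, and it is constant on its support up to a relative error $\lc\delta$. The caps which meet the boundary of the support carry a mass $\lc\eps^{1/6}/\delta=\eps^{1/24}$. All the caps involved lie in $\{u\cdot\omega\ge\kappa/4\}$. On each of them,
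\[
\Big|\avg_\Gamma G\Big|\le2\sum_{\zeta\ne*}\Big|\avg_{\omega\in\Gamma}\big(\mathbf 1_{\xi_{\mathsf c}(\omega)=\zeta}-\Pi(w(\omega),\zeta)\big)\Big| .
\]
Using (G4), we obtain
\[
\Big|\avg_{e\in\DD}G(\omega(e))\Big|\lc\frac{\delta_+^2}{\delta^2}\,R_{\mathsf c}+\eps^{1/24}\le2\eps^{1/30-1/250}.
\]
This is a positive power of $\eps$, even after multiplication by the implicit factor, so it is much smaller than $T^{-16}$. This proves (A4) and completes the proof of Theorem~\ref{theo:HS}. \qed

\section{Extensions and complements}\label{sec:compl}

\subsection{Tagged particles out of equilibrium}

\begin{proof}[Proof of Corollary~\ref{cor:chaos}]
Put $\bar z_i=(\bar x_i,\bar v_i)$. For independent stationary Boltzmann processes,
\[
\int\psi\,f_t^{\otimes K}=\E\Big[\psi(\bar z_1(t),\dots,\bar z_K(t))\prod_{i\le K}\varphi(\bar z_i(0))\Big].
\]
Use the coupling of Theorem~\ref{theo:main}. Except with probability $C/T$, the states $z_i$ and $\bar z_i$ differ by at most $C/T$ at the times $0$ and $t$, for all $i\le K$. The function inside the expectation is bounded and Lipschitz, and the estimate follows.
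\end{proof}

\subsection{The diffusive limit}

\begin{proof}[Proof of Corollary~\ref{cor:BM}]
The velocity of the Boltzmann process is reversible with respect to $M$, and $\mathcal L$ has a spectral gap in $L^2(M)$ \cite{LMT}. We use the theorem of Kipnis and Varadhan \cite{KV}. For a stationary ergodic reversible Markov process and a centred function $g$ with $\langle g,(-\mathcal L)^{-1}g\rangle<\infty$, it states that the diffusively rescaled time integral of $g$ converges in law to a Brownian motion with variance $2\langle g,(-\mathcal L)^{-1}g\rangle t$.

Take for $g$ the components of $v$. By isotropy, $\alpha^{-1}\int_0^{\alpha^2t}\bar v_i(s)\,ds$ converges to a Brownian motion with covariance $2D_0\,t\,\mathrm{Id}$. These processes are independent for different $i$. By Theorem~\ref{theo:main}(i), with probability at least $1-C/T$ they differ from the corresponding hard sphere processes by at most $C/(\alpha T)$, for all $t\le T/\alpha^2$. Since $T/\alpha^2\to\infty$, the corollary follows.
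\end{proof}

\begin{thebibliography}{99}

\bibitem{Al} R.~K. Alexander, \emph{The infinite hard-sphere system}, Ph.D. thesis, University of California, Berkeley, 1975.

\bibitem{BLLS} H.~van Beijeren, O.~E. Lanford, J.~L. Lebowitz and H.~Spohn, Equilibrium time correlation functions in the low-density limit, \emph{J. Stat. Phys.} 22 (1980).

\bibitem{BGS} T.~Bodineau, I.~Gallagher and L.~Saint-Raymond, The Brownian motion as the limit of a deterministic system of hard-spheres, \emph{Invent. Math.} 203 (2016).

\bibitem{BGSS1} T.~Bodineau, I.~Gallagher, L.~Saint-Raymond and S.~Simonella, Cluster expansion for a dilute hard sphere gas dynamics, \emph{J. Math. Phys.} 63 (2022).

\bibitem{BGSS2} T.~Bodineau, I.~Gallagher, L.~Saint-Raymond and S.~Simonella, Long-time correlations for a hard-sphere gas at equilibrium, \emph{Comm. Pure Appl. Math.} 76 (2023).

\bibitem{BBS} C.~Boldrighini, L.~A. Bunimovich and Ya.~G. Sinai, On the Boltzmann equation for the Lorentz gas, \emph{J. Stat. Phys.} 32 (1983).

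\bibitem{CD} N.~Chernov and D.~Dolgopyat, Brownian Brownian motion I, \emph{Mem. Amer. Math. Soc.} 198 (2009).

\bibitem{DHM} Y.~Deng, Z.~Hani and X.~Ma, Long time derivation of the Boltzmann equation from hard sphere dynamics, arXiv:2408.07818, to appear in \emph{Ann. of Math.}

\bibitem{DJW} Y.~Deng, N.~Jiang and Y.~Wu, Long time derivation of the Boltzmann equation from dynamics of short-range potentials, arXiv:2611.20208.

\bibitem{Fo} F.~Foug\`eres, On the derivation of the linear Boltzmann equation from the nonideal Rayleigh gas, \emph{J. Stat. Phys.} 191 (2024).

\bibitem{Kac} M.~Kac, Foundations of kinetic theory, \emph{Proc. Third Berkeley Symposium on Mathematical Statistics and Probability}, vol.~III, 1956.

\bibitem{KV} C.~Kipnis and S.~R.~S. Varadhan, Central limit theorem for additive functionals of reversible Markov processes and applications to simple exclusions, \emph{Comm. Math. Phys.} 104 (1986).

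\bibitem{La} O.~E. Lanford, Time evolution of large classical systems, \emph{Lecture Notes in Physics} 38, Springer, 1975.

\bibitem{LMT} B.~Lods, C.~Mouhot and G.~Toscani, Relaxation rate, diffusion approximation and Fick's law for inelastic scattering Boltzmann models, \emph{Kinet. Relat. Models} 1 (2008).

\bibitem{LT} C.~Lutsko and B.~T\'oth, Invariance principle for the random Lorentz gas---beyond the Boltzmann--Grad limit, \emph{Comm. Math. Phys.} 379 (2020).

\bibitem{MM10} S.~Mischler and C.~Mouhot, Quantitative uniform in time chaos propagation for Boltzmann collision processes, arXiv preprint, January 2010.

\bibitem{MM13} S.~Mischler and C.~Mouhot, Kac's program in kinetic theory, \emph{Invent. Math.} 193 (2013).

\bibitem{PS} M.~Pulvirenti and S.~Simonella, On the cardinality of collisional clusters for hard spheres at low density, \emph{Discrete Contin. Dyn. Syst.} 41 (2021).

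\bibitem{SC} Ya.~G. Sinai and N.~I. Chernov, Ergodic properties of certain systems of two-dimensional discs and three-dimensional balls, \emph{Russian Math. Surveys} 42 (1987).

\end{thebibliography}

\end{document}
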